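\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}
\newtheorem{prob}[prop]{Question}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Pic}{Pic}
\def\RR{{\mathbb R}}
\def\cO{{\mathcal O}}
\def\cA{{\mathcal A}}
\def\cC{{\mathcal C}}
\def\cE{{\mathcal E}}
\def\dbar{\bar\partial}
\def\ddb{\partial\bar\partial}
\def\gau{\hat\omega}

\title[Pluriclosed metrics and Chern numbers]
{Pluriclosed metrics and Chern numbers of non-K\"ahler threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a generic vanishing theorem for vector bundles on a class of
non-K\"ahler threefolds with pluriclosed metrics, and deduce that the
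Chern numbers of these threefolds are zero. It follows that no complex
structure on $S^6$ carries a pluriclosed metric. The same holds for
every complex structure with non-trivial canonical bundle on the
connected sum of $k\ge 2$ copies of $S^3\times S^3$.
\end{abstract}

\maketitle

\section{Introduction}

We find a topological obstruction to pluriclosed metrics on compact
complex threefolds. It applies to the six-sphere and to the connected
sums $\#_k(S^3\times S^3)$.

Let $\omega$ be a hermitian metric on a threefold. (Our manifolds are
compact and connected.) The K\"ahler condition has two standard
weakenings: $\omega$ is balanced if $d\omega^2=0$, and pluriclosed if
$\ddb\omega=0$. Fu, Li and Yau \cite{FLY} proved that the complex
structures on $\#_k(S^3\times S^3)$, $k\ge2$, that arise from conifold
transitions are balanced. They concluded that these structures carry no
pluriclosed metric. This conclusion is now part of a general theorem.
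Fino and Vezzoni conjectured that a manifold with both kinds of metric
is K\"ahler, and this has been proved in \cite{RT,CZ,CM}.

That theorem says nothing about complex structures which are not
balanced. For example, the complex structure on $S^6$ constructed by
Alp\"oge (see the account in \cite{Pe}) fibers over $\mathbf P^1$. Its
fibers are divisors homologous to zero, so it is not balanced. One would
like to know when the underlying smooth manifold already forbids a
pluriclosed metric. Chiose and R\u asdeaconu \cite{CR} found restrictions
on the Bott--Chern and Aeppli numbers of pluriclosed threefolds. From
these, Popovici and Ugarte \cite{PU} deduced that a pluriclosed
six-sphere would have to be a page-$1$-$\ddb$-manifold.

Our results concern the number
$$\delta(X)=2h^{0,1}(X)-b_1(X).$$
It is zero for K\"ahler manifolds. On a pluriclosed threefold it is $0$,
$1$ or $2$. If $b_1(X)=0$, then $\delta(X)=2$ exactly when
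$h^{0,1}(X)\ne0$.

\begin{defi}
Let $(X,\omega)$ be a pluriclosed threefold. A prime divisor $D\subset X$
is null if $\int_D c_1(L)\wedge\omega=0$ for all $L\in\Pic^0(X)$. Here
$c_1(L)$ is the curvature form of any hermitian metric on $L$.
\end{defi}

The exceptional divisor of the blow-up of a point is null. When
$\delta(X)=2$, there are at most $b_2(X)$ null divisors
(Lemma \ref{null}).

\begin{theo}\label{main}
Let $X$ be a pluriclosed threefold with $\delta(X)=2$ and without null
divisors. Let $E$ be a holomorphic vector bundle on $X$. Then for general
$L\in\Pic^0(X)$,
$$H^q(X,E\otimes L)=0\quad\text{for all } q.$$
Consequently $\chi(X,E)=0$ for every $E$, and
$c_1^3(X)=c_1c_2(X)=c_3(X)=0$.
\end{theo}

Here general means outside a proper analytic subset of $H^1(X,\cO_X)$.
The Calabi--Eckmann threefold $S^3\times S^3$ with its standard
pluriclosed metric satisfies the hypotheses. Its blow-up at a point is
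again pluriclosed \cite{FT} and has $c_3=2$. So the hypothesis on
divisors cannot be dropped. It holds automatically when $b_2=0$, and we
obtain

\begin{theo}\label{b2}
Let $X$ be a pluriclosed threefold with $b_2(X)=0$ and $b_1(X)$ even.
Then $b_1(X)=0$, and one of the following holds:
\begin{enumerate}
\item $h^{0,1}(X)=1$, and $X$ has the Betti numbers of $S^3\times S^3$;
\item $h^{0,1}(X)=0$, the canonical bundle is trivial, and $X$ neither
satisfies the $\ddb$-Lemma nor admits a balanced metric.
\end{enumerate}
\end{theo}

\begin{coro}\label{sphere}
No complex structure on $S^6$ admits a pluriclosed metric. For $k\ge2$,
a complex structure on $\#_k(S^3\times S^3)$ admits no pluriclosed metric
if its canonical bundle is non-trivial, or if it satisfies the
$\ddb$-Lemma.
\end{coro}

We should say plainly where this work stops. We do not settle the
questions in \cite{FLY} on the Strominger system and on general singular
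transitions, nor the conjecture \cite{Po} that $\ddb$-manifolds are
balanced. We have no result for $\delta(X)=1$. We also do not exclude
case (2) of Theorem \ref{b2}. In that case every Gauduchon class contains
a closed form, and we expect the K\"ahler criterion of \cite{RT} to rule
it out. We have not checked this, and nothing below depends on it.

We now describe the proof. The plan of obtaining $c_3=0$ from the
vanishing of the cohomology of $E\otimes L$ for general $L$ is due to
Campana, Demailly and Peternell \cite{CDP}. The groups $H^0$ and $H^3$
vanish for reasons of degree. By Serre duality and semicontinuity, the
problem is to find a single $L$ with $H^1(E\otimes L)=0$.

A pluriclosed metric defines an intersection form on Bott--Chern classes
of type $(1,1)$. It satisfies the Hodge index theorem, as on a complex
surface (cf.\ \cite{Bu}). When $\delta(X)=2$, some topologically trivial
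line bundle has positive square for this form. Such a bundle has
$c_1^3=0$, so it is far from ample. We show that, after a divisor is
subtracted, it still behaves like an ample bundle on a surface as far as
$H^1$ is concerned.

For this we follow Mumford's proof of Ramanujam's vanishing theorem
\cite{Re}. A class in $H^1(E\otimes L^{-1})$ defines an extension of $L$
by $E$. This extension violates Bogomolov's inequality \cite{Bo}, and a
destabilizing subsheaf splits it. We need the inequality in a form that
records the first Chern classes of the Harder--Narasimhan quotients, and
not only their slopes. We derive this form from a theorem of Li, Zhang
and Zhang \cite{LZZ}. For metrics that are both Gauduchon and
astheno-K\"ahler, related inequalities are in \cite{ZZ}.

Section 2 sets up the intersection form, and Section 3 proves the
vanishing of $H^1$. Section 4 contains the proofs of the results above.
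Three lemmas used in Section 3 are proved in Section 5.

The examples known to us suggest that the vanishing of the Chern numbers
has a geometric cause.

\begin{prob}
Does every threefold as in Theorem \ref{main} carry a holomorphic vector
field without zeros?
\end{prob}

\section{The intersection form of a pluriclosed metric}

Let $(X,\omega)$ be a pluriclosed threefold. We write
$N=H^{1,1}_{BC}(X,\RR)$ for the space of closed real $(1,1)$-forms modulo
$i\ddb$ of real functions. It is finite dimensional and can be computed
with currents. By duality with Aeppli cohomology, a class in $N$ is
determined by its pairings with the smooth $\ddb$-closed $(2,2)$-forms
\cite{Sc}.

First Chern classes are taken in $N$. For a torsion free sheaf $S$ we put
$c_1(S)=c_1(\det S)$. We use the same letter for a divisor and for its
class.

By Gauduchon's theorem \cite{Ga}, there is a metric $\gau$ conformal to
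$\omega$ with $\ddb\gau^2=0$. We normalize it by $\int_X\gau^3=1$. For
$\alpha,\beta\in N$, the numbers
$$\alpha\cdot\beta=\int_X\alpha\wedge\beta\wedge\omega
\quad\text{and}\quad
\deg\alpha=\int_X\alpha\wedge\gau^2$$
do not depend on the representatives. By the Lelong--Poincar\'e formula,
$\alpha\cdot D=\int_D\alpha\wedge\omega$ and $\deg D=\int_D\gau^2$ for
every divisor $D$.

A real $(1,1)$-form decomposes as $\alpha=\alpha^\circ+t\gau$, where $t$
is a function and $\alpha^\circ\wedge\gau^2=0$. With the pointwise norm
suitably normalized,
\begin{equation}\label{point}
\alpha\wedge\alpha\wedge\omega=(t^2-|\alpha^\circ|^2)\,d\nu,
\qquad d\nu=\gau^2\wedge\omega.
\end{equation}

\begin{lemm}\label{index}
The intersection form is negative definite on $N_0=\ker(\deg)$.
\end{lemm}

\begin{proof}
Since $\gau$ is Gauduchon, the image of $u\mapsto i\ddb u\wedge\gau^2$
consists of the top degree forms with integral zero. So a class of degree
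zero has a representative with $t=0$. Now apply \eqref{point}.
\end{proof}

We next look at topologically trivial line bundles. A $\dbar$-closed
$(0,1)$-form $a$ defines a holomorphic structure $\dbar+a$ on the trivial
line bundle, which we call $L_a$. Let $a$ range over a linear space of
representatives of $H^1(X,\cO_X)$. Then the $L_a$ form a holomorphic
family that exhausts $\Pic^0(X)$. The first Chern class of $L_a$ is
$$c(a)=\tfrac{i}{2\pi}(\partial a-\dbar\bar a).$$
Let $\Pi\subset N$ be the image of the $\RR$-linear map
$c:H^1(X,\cO_X)\to N$. The following is closely related to the results of
\cite{CR}.

\begin{lemm}\label{plane}
The space $\Pi$ is the kernel of $N\to H^2(X,\RR)$, and
$\dim\Pi=\delta(X)$. If $\delta(X)\ge2$, then $\delta(X)=2$ and the
intersection form has signature $(1,1)$ on $\Pi$.
\end{lemm}

\begin{proof}
Every $c(a)$ is $d$-exact. Conversely, suppose $\xi$ is a real $1$-form
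and $d\xi$ has type $(1,1)$. Then $\dbar\xi^{0,1}=0$ and
$d\xi=c(-2\pi i\,\xi^{0,1})$.

If $c(a)=0$ in $N$, we may change $a$ by a $\dbar$-exact form so that
$a-\bar a$ is closed. Hence the kernel of $c$ is the image of the map
$H^1(X,\RR)\to H^1(X,\cO_X)$, $\xi\mapsto i\xi^{0,1}$. This map is
injective. Indeed, if $\xi$ is closed and $\xi^{0,1}=\dbar g$, then
$\operatorname{Im}g$ is pluriharmonic, hence constant, and
$\xi=d\operatorname{Re}g$. Thus $\dim\Pi=\delta(X)$.

Since $\dbar a=0$, we have
$$c(a)^2+c(ia)^2=\pi^{-2}\,\partial a\wedge\dbar\bar a
=-\pi^{-2}\,\ddb(a\wedge\bar a).$$
Integrating against $\omega$ gives
$c(ia)\cdot c(ia)=-c(a)\cdot c(a)$. So the positive and the negative
index of the intersection form on $\Pi$ are equal. By Lemma \ref{index},
the positive index is at most $1$ and the negative index is at least
$\dim\Pi-1$. The last assertion follows.
\end{proof}

From here through Section 3 we assume $\delta(X)=2$. Then $N$ contains a
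class of positive square. Hence $N_0$ is a hyperplane, and the
intersection form is positive on its orthogonal line. So there is a class
$h\in N$ with
$$h\cdot\alpha=\deg\alpha\quad\text{for all }\alpha\in N,
\qquad \eta:=h\cdot h>0.$$
Each $\alpha\in N$ can be written as $(\deg\alpha/\eta)\,h+\alpha_0$ with
$\alpha_0\in N_0$. Putting $\|\alpha_0\|^2=-\alpha_0\cdot\alpha_0$, we
get
\begin{equation}\label{lorentz}
\alpha\cdot\alpha=(\deg\alpha)^2/\eta-\|\alpha_0\|^2.
\end{equation}

\begin{lemm}\label{null}
There are at most $b_2(X)$ null divisors.
\end{lemm}

\begin{proof}
Their classes lie in $\Pi^\perp$. By Lemma \ref{plane} and
\eqref{lorentz}, this space is negative definite and injects into
$H^2(X,\RR)$. So it suffices to show that the classes are linearly
independent.

Distinct prime divisors satisfy $D\cdot D'\ge0$, by the
Lelong--Poincar\'e formula on a resolution of $D'$. A linear relation
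would equate two non-negative combinations of null divisors with no
common component. Their common class would have non-negative square, so
it would be zero. But a non-zero effective combination has positive
degree.
\end{proof}

We shall use three cones in $N$. The first is the forward cone
$$\cC=\{\alpha\mid \alpha\cdot\alpha\ge0,\ \deg\alpha\ge0\}.$$
By \eqref{lorentz} it is self-dual, and an interior point of $\cC$ pairs
positively with every non-zero element of $\cC$.

The second is $\cE=\cC+\cE'$, where $\cE'$ is the closed convex cone
generated by the prime divisors. The degree dominates a norm on $\cC$, by
\eqref{lorentz}. It does so on $\cE'$ as well, because
$|\int_D\psi|\le C_\psi\deg D$ for each smooth $(2,2)$-form $\psi$.
Therefore $\cE$ is closed, and the degree dominates a norm on $\cE$.

The third is
$$\cA=\{y\in N\mid\text{for some }\epsilon>0,\
y\cdot\alpha\ge\epsilon\deg\alpha\text{ for all }\alpha\in\cE\}.$$
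This is an open convex cone containing $h$. It lies in the interior of
$\cC$, and its closure is the dual cone of $\cE$.

\section{Vanishing of the first cohomology}

In this section we prove

\begin{prop}\label{van}
Let $y\in\cA$, and let $E$ be a holomorphic vector bundle on $X$. There
is a $k_0$ such that $H^1(X,E\otimes L^{-1})=0$ for every line bundle $L$
with $c_1(L)=ky$ and $k\ge k_0$.
\end{prop}

Slopes of sheaves are taken with respect to $\gau$. A holomorphic vector
bundle $V$ has a Harder--Narasimhan filtration \cite{Br}
$$0=F_0\subset F_1\subset\dots\subset F_m=V.$$
The quotients $Q_i=F_i/F_{i-1}$ are torsion free and semistable. We
denote their ranks by $r_i$ and their slopes by $\mu_1>\dots>\mu_m$. We
also write $\mu_{\max}(V)=\mu_1$ and $\mu_{\min}(V)=\mu_m$.

Let $\Theta$ be $\frac{i}{2\pi}$ times the Chern curvature of a hermitian
metric on $V$. We put
$$\ch_2(V)\cdot\omega=\tfrac12\int_X\tr(\Theta\wedge\Theta)\wedge\omega.$$
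Since $\ddb\omega=0$, this number is independent of the metric and is
additive in exact sequences of vector bundles \cite{BC}.

The proof of the Proposition rests on three lemmas, which are proved in
Section 5.

\begin{lemm}\label{bog}
For every holomorphic vector bundle $V$,
$$2\ch_2(V)\cdot\omega\le\sum_{i=1}^m\frac{c_1(Q_i)\cdot c_1(Q_i)}{r_i}.$$
\end{lemm}

\begin{lemm}\label{sub}
Given $y\in\cA$ and $E$, there is a constant $C$ such that
$c_1(S)\cdot y\le C$ for all coherent subsheaves $S\subset E$.
\end{lemm}

\begin{lemm}\label{res}
Given $E$, there is a constant $C$ with the following property. If $M$ is
a line bundle, $D$ is a prime divisor, and
$H^0(D,E\otimes M^{-1}|_D)\ne0$, then $c_1(M)\cdot D\le C\deg D$.
\end{lemm}

\begin{proof}[Proof of Proposition \ref{van}]
We rescale $y$ so that $\deg y=1$, and put $\kappa=y\cdot y>0$. Below,
$k\ge1$, and $C$ denotes constants that depend only on $(X,\omega)$, $y$
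and $E$. A class in $H^1(X,E\otimes L^{-1})$ is an extension
\begin{equation}\label{ext}
0\longrightarrow E\longrightarrow V\longrightarrow L\longrightarrow0.
\end{equation}
We shall show that it splits when $k$ is large. Let $F_i$, $Q_i$, $r_i$
and $\mu_i$ refer to the Harder--Narasimhan filtration of $V$.

We first bound the slopes. A semistable subsheaf of $V$ either lies in
$E$ or maps non-trivially to $L$. A semistable quotient of $V$ either
receives a non-zero map from $E$ or is a quotient of $L$. As $\deg L=k$,
this gives
\begin{equation}\label{slopes}
-C\le\mu_m\le\mu_1\le k+C.
\end{equation}

Next put $s_i=c_1(F_i)\cdot y$. The sheaf $F_i$ is an extension of its
image in $L$ by $F_i\cap E$. The image is either zero or has determinant
$L(-D_i)$ with $D_i\ge0$, and $D_i\cdot y\ge0$. By Lemma \ref{sub},
\begin{equation}\label{partial}
s_i\le k\kappa+C\quad\text{for all } i,\qquad |s_m-k\kappa|\le C.
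\end{equation}

The class $c_1(Q_i)-r_i\mu_iy$ has degree zero, so its square is not
positive. This says that
$$\frac{c_1(Q_i)\cdot c_1(Q_i)}{r_i}
\le2\mu_i(s_i-s_{i-1})-\kappa r_i\mu_i^2.$$
Summing by parts, and using \eqref{slopes} and \eqref{partial}, we get
$$\sum_{i=1}^m\mu_i(s_i-s_{i-1})
=\sum_{i=1}^{m-1}(\mu_i-\mu_{i+1})s_i+\mu_ms_m\le\mu_1k\kappa+Ck.$$
On the other hand, \eqref{ext} gives
$2\ch_2(V)\cdot\omega=k^2\kappa+2\ch_2(E)\cdot\omega$. Lemma \ref{bog}
now yields
$$k^2\kappa-C\le2\mu_1k\kappa+Ck-\kappa r_1\mu_1^2,$$
and therefore
$$(k-\mu_1)^2+(r_1-1)\mu_1^2\le Ck.$$
So for large $k$ we have $\mu_1\ge k-C\sqrt k$ and $r_1=1$.

Thus $M=F_1$ is a saturated subsheaf of rank one. It is reflexive, hence
a line bundle, and the inclusion $M\to V$ vanishes only in codimension at
least two. Since $\deg M>\mu_{\max}(E)$, the composite $M\to L$ is not
zero. Let $D=\sum n_jD_j$ be its zero divisor. Then $M=L(-D)$ and
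$$\deg D=k-\mu_1\le C\sqrt k.$$

It remains to show that $D=0$. Over $D_j$, the map $M\to V$ is not
identically zero and takes its values in $E$. We apply Lemma \ref{res} to
each $D_j$ and sum with the multiplicities $n_j$. This gives
$$k\,y\cdot D-D\cdot D=c_1(M)\cdot D\le C\deg D.$$
Now $y\cdot D\ge\epsilon\deg D$ because $y\in\cA$, and
$D\cdot D\le(\deg D)^2/\eta$ by \eqref{lorentz}. If $D\neq0$, we divide
by $\deg D$ and find $\epsilon k\le C\sqrt k$. This is false for large
$k$. Hence $M\to L$ is an isomorphism, and \eqref{ext} splits.
\end{proof}

\section{The Chern numbers}

The plane $\Pi$ need not meet $\cA$. We correct this by subtracting a
divisor, as in the Zariski decomposition on a surface.

\begin{lemm}\label{zar}
Suppose $\delta(X)=2$. There are $a\in H^1(X,\cO_X)$ and a divisor
$G\ge0$ such that $c(a)-G\in\cA$.
\end{lemm}

\begin{proof}
By Lemma \ref{plane} there is a $y\in\Pi$ in the interior of $\cC$. Let
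$\mathcal B$ be the set of sums $z+\sum n_jD_j$, where $z\in\cA$, the
$D_j$ are finitely many prime divisors, and the $n_j\ge0$ are real. It is
a non-empty open convex cone. We claim that $y\in\mathcal B$.

Otherwise there is a non-zero $w\in N$ that pairs non-negatively with
$\mathcal B$ and satisfies $w\cdot y\le0$. Then $w$ pairs non-negatively
with $\cE'$ and with $\cA$. The latter means that $w\in\cE$, so we can
write $w=v+e$ with $v\in\cC$ and $e\in\cE'$. If $e\cdot e\ge0$, then
$e\in\cC$ and so $w\in\cC$. If $e\cdot e<0$, then $w\cdot e\ge0$ forces
$v\cdot e>0$, and
$$w\cdot w=v\cdot v+v\cdot e+w\cdot e>0.$$
So again $w\in\cC$. In both cases $w\cdot y>0$, which is a contradiction.

Hence $y-\sum n_jD_j\in\cA$ for some $n_j\ge0$. Since $\cA$ is open, we
may take the $n_j$ rational. Clearing denominators proves the Lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We use Grauert's semicontinuity theorem, on $X$ and on its prime
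divisors. It shows that each cohomology group below is zero for general
$b\in H^1(X,\cO_X)$ as soon as it is zero for one $b$.

A non-zero section of $E\otimes L_b$ gives
$-\deg c(b)\le\mu_{\max}(E)$. The degree is not identically zero on
$\Pi$, so this fails for some $b$. Hence $H^0(X,E\otimes L_b)=0$ for
general $b$.

We turn to $H^1$. Take $a$ and $G$ as in Lemma \ref{zar}, and apply
Proposition \ref{van} to a high power of $L_a(-G)$. We find an integer
$k>0$ with $H^1(X,E(kG)\otimes L_{-ka})=0$. Therefore
\begin{equation}\label{kG}
H^1(X,E(kG)\otimes L_b)=0\quad\text{for general } b.
\end{equation}
Choose divisors $0=G_0<G_1<\dots<G_p=kG$ such that each
$D_l=G_l-G_{l-1}$ is prime. We have exact sequences
$$H^0(D_l,E(G_l)\otimes L_b|_{D_l})\to H^1(X,E(G_{l-1})\otimes L_b)
\to H^1(X,E(G_l)\otimes L_b).$$
Since $D_l$ is not null, the real linear function
$b\mapsto c(b)\cdot D_l$ takes arbitrarily negative values. Lemma
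\ref{res}, applied to $E(G_l)$ and $M=L_{-b}$, shows that the first group
vanishes for some $b$. So it vanishes for general $b$. Thus for general
$b$ the group $H^1(X,E\otimes L_b)$ injects into the group in \eqref{kG},
and is zero.

We apply these two results to $E^*\otimes K_X$ and use Serre duality.
This shows that $H^3(X,E\otimes L_b)$ and $H^2(X,E\otimes L_b)$ vanish
for general $b$ as well.

The bundles $E$ and $E\otimes L_b$ are topologically isomorphic, so
$\chi(X,E)=0$ by the Riemann--Roch theorem. The same theorem gives
$$\chi(\cO_X)=\frac{c_1c_2}{24},\qquad
\chi(K_X^{-1})=\frac{c_1^3}{2}+\frac{c_1c_2}{8},\qquad
\chi(\Omega_X^1)=\frac{c_1c_2}{24}-\frac{c_3}{2}.$$
Hence all three Chern numbers vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{b2}]
Since $b_1$ is even, $\delta(X)$ is $0$ or $2$. Since $b_2=0$, we have
$N=\Pi$.

Suppose $\delta(X)=2$. There are no null divisors by Lemma \ref{null}, so
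Theorem \ref{main} gives
$$0=c_3(X)=2-2b_1-b_3.$$
As $b_1$ is even, we get $b_1=0$ and $b_3=2$. Then $h^{0,1}=1$, and we
are in case (1).

Suppose $\delta(X)=0$, so that $N=0$. Let $\xi$ be a closed real
$1$-form. The closed real form $i\partial\xi^{0,1}$ equals $i\ddb u$ for
a real function $u$. After replacing $\xi$ by $\xi-du$, the form
$\xi^{1,0}$ is closed. Then $i\xi^{1,0}\wedge\xi^{0,1}$ is closed and
semipositive. Its degree is zero because $N=0$, and so $\xi=0$. Thus
$b_1=0$ and $h^{0,1}=0$.

Because $b_2=0$, we have $\chi(\cO_X)=c_1c_2/24=0$. This reads
$h^{0,3}=1+h^{0,2}$, so $K_X$ has a non-zero section. Since $\deg K_X=0$,
the section has no zeros, and $K_X$ is trivial.

If $X$ satisfied the $\ddb$-Lemma, we could write
$\partial\omega=\ddb\beta$ for a $(1,0)$-form $\beta$. With
$\sigma=\partial\beta$, the form $\omega+\sigma+\bar\sigma$ would be
closed. Its cube $\omega^3+6\,\omega\wedge\sigma\wedge\bar\sigma$ is
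positive, which contradicts $b_2=0$. Finally, a compact complex manifold
with a pluriclosed metric and a balanced metric is K\"ahler
\cite[Theorem A]{CM}. As $b_2=0$, the threefold $X$ is not balanced. We
are in case (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{sphere}]
On $S^6$ and on $\#_k(S^3\times S^3)$, $k\ge2$, we have $b_1=b_2=0$ and
$b_3\ne2$. So a pluriclosed metric would put us in case (2) of Theorem
\ref{b2}. This proves the second statement. In case (2) there is a
non-zero holomorphic $3$-form $\Omega$. It is closed, and
$\int_X\Omega\wedge\bar\Omega\ne0$, so $b_3>0$. This excludes $S^6$.
\end{proof}

\section{Proofs of Lemmas \ref{bog} to \ref{res}}

For a hermitian metric $H$ on $V$, write $\Theta=\Theta^\circ+A\,\gau$
with $\Theta^\circ\wedge\gau^2=0$. The hermitian endomorphism $A=A_H$ is
the mean curvature, normalized so that $\int_X\tr A\;\gau^3=\deg V$.

We quote one result from gauge theory. Li, Zhang and Zhang \cite{LZZ},
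building on the Donaldson--Uhlenbeck--Yau theorem of Li and Yau
\cite{LY}, proved the following. On a compact Gauduchon manifold, every
holomorphic vector bundle has smooth metrics whose mean curvatures
approximate its Harder--Narasimhan type in $L^p$, for any $p<\infty$. We
need only this consequence: there are smooth metrics $H_j$ on $V$ with
\begin{equation}\label{AB}
\lim_{j\to\infty}\int_X\tr(A_{H_j}^2)\,\gau^3=\sum_{i=1}^m r_i\mu_i^2.
\end{equation}

\begin{proof}[Proof of Lemma \ref{bog}]
Outside an analytic set $Z$ of codimension at least two, all the $F_i$
are subbundles. Given $H$, let $\pi_i$ be the orthogonal projection onto
$F_i$ over $X\setminus Z$. We put
$$p_i=\pi_i-\pi_{i-1},\qquad \Phi=\sum\mu_ip_i.$$
By the Gauss--Codazzi formula, the first Chern form of the induced metric
on $F_i$ is
$$\gamma_i=\tr(\pi_i\Theta)-\beta_i.$$
Here $\beta_i$ is a semipositive $(1,1)$-form, and $\beta_0=\beta_m=0$.

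The form $\gamma_i$ is integrable and represents $c_1(F_i)$ as a current.
Indeed, let $\sigma_i$ be the natural map from $\det F_i$ to an exterior
power of $V$. Then $\gamma_i$ differs from a smooth representative by
$-\frac{i}{2\pi}\ddb\log|\sigma_i|^2$. The function $\log|\sigma_i|^2$ is
quasi-plurisubharmonic and is smooth outside $Z$. Its Hessian has measure
coefficients and does not charge $Z$, because $Z$ has codimension at
least two.

In particular,
$$\int_X\tr(\pi_iA)\,\gau^3=\deg F_i+B_i,\qquad
B_i=\int_X\beta_i\wedge\gau^2\ge0.$$
Writing $\Phi=\sum_{i<m}(\mu_i-\mu_{i+1})\pi_i+\mu_m\mathrm{Id}$, we
obtain
$$\int_X|A-\Phi|^2\,\gau^3+2\sum_{i<m}(\mu_i-\mu_{i+1})B_i
=\int_X\tr(A^2)\,\gau^3-\sum r_i\mu_i^2.$$
We now take $H=H_j$, and omit the index $j$. By \eqref{AB}, as
$j\to\infty$,
\begin{equation}\label{conv}
|A-\Phi|\to0\ \text{ in }L^2,\qquad \beta_i\to0\ \text{ in }L^1.
\end{equation}

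Consider the real $(1,1)$-forms
$\alpha_i=\tr(p_i\Theta)=\alpha_i^\circ+t_i\gau$. By \eqref{conv}, the
functions $t_i=\tr(p_iA)$ converge to $r_i\mu_i$ in $L^2$. At each point
of $X\setminus Z$, we complete the $p_i/\sqrt{r_i}$ to an orthonormal
basis of the hermitian endomorphisms of $V$. We expand $\Theta$ in this
basis and apply \eqref{point} to each coefficient. This gives
\begin{equation}\label{CW}
2\ch_2(V)\cdot\omega\le
\int_X\Bigl(\tr(A^2)-\sum_i\frac{|\alpha_i^\circ|^2}{r_i}\Bigr)d\nu.
\end{equation}
The left side does not depend on $j$, and $\tr(A^2)\to\sum r_i\mu_i^2$ in
$L^1$. Hence the $\alpha_i$ are bounded in $L^2$. Along a subsequence
they converge weakly to forms
$\tilde\alpha_i=\tilde\alpha_i^\circ+r_i\mu_i\gau$. The $L^2$-norm is
weakly lower semicontinuous, so \eqref{CW} and \eqref{point} imply
$$2\ch_2(V)\cdot\omega\le\sum_i\frac1{r_i}
\int_X\tilde\alpha_i\wedge\tilde\alpha_i\wedge\omega.$$

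It remains to compute these integrals. We have
$\alpha_i=(\gamma_i-\gamma_{i-1})+(\beta_i-\beta_{i-1})$. By
\eqref{conv}, the form $\tilde\alpha_i$ is a weak limit of closed
currents in the class $c_1(Q_i)$. It is therefore closed and lies in the
same class. So $\tilde\alpha_i=\theta_i+i\ddb u_i$, with $\theta_i$ a
smooth representative and $u_i$ a distribution. Taking the trace and
using elliptic regularity, we see that $u_i\in W^{2,2}$. Approximating
$u_i$ in $W^{2,2}$ by smooth functions, we conclude that
$$\int_X\tilde\alpha_i\wedge\tilde\alpha_i\wedge\omega
=c_1(Q_i)\cdot c_1(Q_i).$$
This proves Lemma \ref{bog}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{sub}]
We may assume $\deg y=1$. A subsheaf $S\subset E$ of rank $l\ge1$ gives a
non-zero map $\det S\to\Lambda^lE$. Let $D$ be the divisorial part of its
zero locus, and put $M=(\det S)(D)$. We obtain a map
$\sigma:M\to\Lambda^lE$ that vanishes only in codimension at least two.
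Since $D\cdot y\ge0$, it is enough to bound $P\cdot y$ from below, where
$P=-c_1(M)$.

By Hironaka's theorem, there are a modification $\pi:X'\to X$ with $X'$
smooth and a divisor $G\ge0$ with $\dim\pi(G)\le1$, such that $\sigma$
makes $(\pi^*M)(G)$ a subbundle of $\pi^*\Lambda^lE$. Fix a metric on
$E$, and let $-\theta$ be the first Chern form of this subbundle. Then
$\theta$ represents $\pi^*P-G$. Curvature decreases in subbundles, so
$$\theta':=\theta+C_1\pi^*\omega\ge0$$
for a constant $C_1$ that does not depend on $S$.

The pullback of any $4$-form on $X$ integrates to zero over $G$. This has
two consequences. First,
$$0\le\int_{X'}\theta'\wedge\pi^*\gau^2=\deg P+C_2,\qquad
C_2=C_1\int_X\omega\wedge\gau^2.$$
Second, since $\theta\wedge\pi^*\omega$ is $\ddb$-closed,
$$\int_{X'}\theta^2\wedge\pi^*\omega
=P\cdot P-\int_G\theta\wedge\pi^*\omega
=P\cdot P-\int_G\theta'\wedge\pi^*\omega\le P\cdot P.$$
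The metrics $\omega$ and $\gau$ are comparable. Therefore
\begin{align*}
0\le\int_{X'}(\theta')^2\wedge\pi^*\omega
&\le P\cdot P+2C_1\int_{X'}\theta'\wedge\pi^*\omega^2\\
&\le P\cdot P+C_3(\deg P+C_2).
\end{align*}

Put $d=\deg P$, so that $d\ge-C_2$. By \eqref{lorentz}, the components of
$P$ and $y$ in $N_0$ satisfy
$$\|P_0\|^2\le\frac{d^2}{\eta}+C_3(d+C_2)
\le\Bigl(\frac{|d|}{\sqrt\eta}+C_4\Bigr)^2,
\qquad \|y_0\|^2\le\frac1\eta.$$
It follows that
$$P\cdot y\ge\frac d\eta-\|P_0\|\,\|y_0\|
\ge\frac{d-|d|}{\eta}-\frac{C_4}{\sqrt\eta}
\ge-\frac{2C_2}{\eta}-\frac{C_4}{\sqrt\eta}.$$
This proves Lemma \ref{sub}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{res}]
Fix a metric on $E$ and a constant $C_1$ such that its curvature form
satisfies $\langle\Theta e,e\rangle\le C_1|e|^2\omega$ for all $e\in E$.
Let $\gamma$ be the first Chern form of a metric on $M$, and let
$\rho:D'\to D$ be a resolution. A non-zero section of
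$E\otimes M^{-1}|_D$ pulls back to a non-zero section $s$ on $D'$. In the
sense of currents,
$$\tfrac{i}{2\pi}\ddb\log|s|^2\ge\rho^*(\gamma-C_1\omega).$$
We integrate this against $\rho^*\omega$, which is semipositive and
$\ddb$-closed. The left side contributes zero, so
$$c_1(M)\cdot D=\int_D\gamma\wedge\omega\le C_1\int_D\omega^2
\le C\deg D.$$
This proves Lemma \ref{res}.
\end{proof}

\end{document}
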